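\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{goal}{Goal and Main Results}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\norm}[1]{\|{#1}\|}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
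\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}

\title[Finite multiplicities for real double flag varieties]
{Finite multiplicities for real double flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be a reductive subgroup of a real reductive group $G$, and let
$P\subset G$, $Q\subset L$ be arbitrary parabolic subgroups. Suppose that $L$ has
finitely many orbits on the real variety $G/P\times L/Q$. We prove that the
$L$-intertwiners between the associated degenerate principal series form a finite
dimensional space, as do all higher Ext groups. Nothing is assumed about the
complexification. A converse holds once Levi subgroups are taken into account. The
proof gives a finiteness criterion for arbitrary Casselman--Wallach representations
in terms of their real wave front sets.
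\end{abstract}

\maketitle

\section*{Introduction}

Double flag varieties with finitely many orbits have been investigated mainly over
$\C$ (see \cite{MWZ,NOc,HNOO,FN1,FN2}). Nishiyama and {\O}rsted \cite{NO} took up
the real case for the pair $(\Sp_{2n}(\R),\GL_n(\R))$, from two sides: (1) the
orbits of the smaller group, and (2) the equivariant operators between degenerate
principal series, which are symmetry breaking operators in the sense of \cite{KS}.
The present paper concerns the general relation between (1) and (2). We show that
finiteness of the \emph{real} orbits forces finiteness of multiplicities, for every
reductive pair and all parabolic subgroups.

Two cases were known. Kobayashi and Oshima \cite{KO} settled the case of minimal
parabolic subgroups. For general parabolic subgroups, Tauchi \cite{T2} and
Aizenbud--Gourevitch \cite{AG} obtained finite multiplicities when the
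\emph{complexified} variety has finitely many orbits. The criteria of \cite{AG} and
\cite{Ki} for more general representations are also conditions on complex
varieties. One cannot simply replace ``complex'' by ``real'' in these results.
Tauchi \cite{T1} found a non-reductive subgroup with finitely many orbits on a real
partial flag variety for which a multiplicity is infinite; see also \cite{AGKL} and
its erratum. We prove that reductive subgroups never behave in this way.

\bigskip

We now describe the setting. A \emph{real reductive group} means an open subgroup
of the group of real points of a connected reductive algebraic group. Reductive
subgroups are assumed to come in the same way from algebraic subgroups. Let
$L\subset G$ be such a pair, not necessarily symmetric. For parabolic subgroups
$P\subset G$ and $Q\subset L$, the group $L$ acts diagonally on
\[
X=G/P\times L/Q ,
\]
and $X$ is \emph{of finite type} if there are finitely many orbits. We allow $Q=L$.
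For a finite dimensional representation $\tau$ of $P$, let $\Ind_P^G\tau$ be the
space of smooth sections of $G\times_P\tau$, and similarly for $L$. These are the
\emph{degenerate principal series}.

Let $\Pi$ and $\pi$ be Casselman--Wallach representations of $G$ and $L$, that is,
smooth admissible Fr\'echet representations of moderate growth and finite length.
With $K_L$ a maximal compact subgroup of $L$, put
\[
\Ext^q_L(\Pi,\pi):=H_q(\lie{l},K_L;\Pi\,\widehat\otimes\,\pi^\vee)^* ,
\]
the continuous dual of the relative Lie algebra homology. For $q=0$ this is the
space $\Hom_L(\Pi,\pi)$ of continuous intertwiners. We identify Lie algebras with
their duals by a trace form, and write $\pr:\lie{g}\to\lie{l}$ for the orthogonal
projection. Let $\WF(\Pi)\subset\lie{g}$ be the wave front set at the identity of
the character of $\Pi$, together with $0$. For irreducible $\Pi$ it is the familiar
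finite union of real nilpotent orbits \cite{BV,Ho,Ro}.

\begin{goal}
We establish the following.
\begin{enumerate}
\item If $X$ is of finite type, then $\Hom_L(\Pi,\pi)$ and all $\Ext_L^q(\Pi,\pi)$
are finite dimensional, for all subquotients $\Pi$ of $\Ind_P^G\tau$ and $\pi$ of
$\Ind_Q^L\sigma$. Conversely, $X$ is of finite type if multiplicities are finite for
$X$ and for the smaller double flag varieties fixed by the split tori of $L$. See
Theorem~\ref{thm:main}.
\item For arbitrary $\Pi$ and $\pi$, the same finiteness holds provided that
$0\in\overline{\Ad(L)\xi}$ for every $\xi\in\WF(\Pi)$ with $\pr\xi\in\WF(\pi)$. See
Theorem~\ref{thm:pair}.
\item If $X$ is of finite type, then for generic induction parameters every
intertwiner belongs to an entire family of intertwiners. Moreover
$\sum_q(-1)^q\dim\Ext^q_L$ does not depend on the parameters. See
Theorem~\ref{thm:family}.
\end{enumerate}
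\end{goal}

Let us comment on the method. When the complexification has infinitely many orbits,
the equations of invariance need not be holonomic, so we argue in the real
cotangent bundle. Finiteness of orbits turns out to be equivalent to a dynamical
property: the group can shrink every covector conormal to an orbit to length zero.
We then show that this property makes the homology complex Fredholm on Sobolev
spaces of high order. The estimate is a form of Witten's deformation \cite{Wi}, with
the logarithm of the length of a covector in place of a Morse function. Weights of
this kind are familiar in hyperbolic dynamics; for Koszul complexes of abelian
Anosov actions see \cite{GGHW}. For compact $L$, wave front sets were already used
to prove finite multiplicities by Kobayashi \cite{Ko}.

We do not know whether the smaller varieties can always be omitted from the
converse in (1); see Remark~\ref{rem:converse}.

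\section{Elementary properties of reductive pairs}

Until \S\ref{sec:intertwiners} we work with one reductive subgroup $H\subset G$ and
one flag variety. Afterwards we shall take the diagonal subgroup of $G\times L$.

Realize $G$ and $H$ as matrix groups stable under transposition. Let $\theta$ be the
resulting Cartan involution, with maximal compact subgroups $K\supset K_H$ and Cartan
decompositions $\lie{g}=\lie{k}\oplus\lie{s}$ and $\lie{h}=\lie{k}_H\oplus\lie{s}_H$.
Fix a maximal abelian subspace $\lie{a}_H\subset\lie{s}_H$. Let $B$ be the trace
form and $|\xi|^2=-B(\xi,\theta\xi)$. Orthogonal complements in $\lie{g}$ refer to
$B$. For $Y,\xi\in\lie{g}$ we have
\begin{equation}\label{eq:gradient}
\frac{d}{dt}\Big|_{t=0}|\Ad(e^{tY})\xi|^2=-2B(Y,[\xi,\theta\xi]),
\qquad [\xi,\theta\xi]\in\lie{s}.
\end{equation}
Call $\xi$ \emph{unstable} if $0\in\overline{\Ad(H)\xi}$. By the Hilbert--Mumford
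theorem over $\R$ \cite{Bi,RS}, an unstable $\xi$ lies in the sum $\lie{n}_Y$ of the
positive eigenspaces of $\ad Y$ for some $Y\in\lie{s}_H$. For a closed $H$-stable
cone $\Xi\subset\lie{g}$ we consider the condition
\begin{equation}\label{eq:U}
\text{every element of $\Xi\cap\lie{h}^\perp$ is unstable.}\tag{U}
\end{equation}

\begin{lemma}\label{lem:minimal}
\begin{enumerate}
\item If $\xi\ne0$ and $[\xi,\theta\xi]\in\lie{h}^\perp$, then $f(\xi)\neq0$ for some
real homogeneous $H$-invariant polynomial $f$ of positive degree.
\item $\Xi$ satisfies \eqref{eq:U} if and only if there is no $\xi\in\Xi\setminus0$
with $\xi\in\lie{h}^\perp$ and $[\xi,\theta\xi]\in\lie{h}^\perp$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Extend the norm to a Hermitian norm on $\lie{g}_\C$. The derivative in
\eqref{eq:gradient} for $Y\in\lie{h}_\C$ is $-2\operatorname{Re}B(Y,[\xi,\theta\xi])=0$.
An orbit of a complex reductive group on which the norm has a critical point is
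closed \cite{KN}. Thus a homogeneous invariant separates $\xi$ from $0$, and we take
its real or imaginary part.

(2) Such a $\xi$ is not unstable, by (1). Conversely, suppose that
$\xi'\in\Xi\cap\lie{h}^\perp$ is not unstable. A shortest vector $\xi$ of
$\overline{\Ad(H)\xi'}$ then has the stated properties, by \eqref{eq:gradient}.
\end{proof}

\section{$H$-orbits on the flag variety $G/P$}

Let $X=G/P$, and let $\lie{n}_P$ be the Lie algebra of the unipotent radical of $P$.
The moment map $\Phi:T^*X\to\lie{g}$ identifies $T_x^*X$ with $\lie{g}_x^\perp$, and
its image is the closed cone $\Ad(G)\lie{n}_P$. The set
\[
Z=\Phi^{-1}(\lie{h}^\perp)
\]
is the union of the conormal bundles $T_O^*X$ of the $H$-orbits $O$. The Liouville
form $\alpha$ of $T^*X$ vanishes on each conormal bundle. The orbits are
semialgebraic submanifolds, and the union $X_d$ of the $d$-dimensional orbits is
semialgebraic.

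\begin{lemma}\label{lem:count}
If $\dim X_d\le d$ for all $d$, there are finitely many orbits. Otherwise there are
uncountably many.
\end{lemma}

\begin{proof}
Suppose $\dim X_d=d$. The points at which $X_d$ is not a $d$-dimensional
$C^1$-submanifold form an $H$-stable set of dimension less than $d$, which must be
empty. So the orbits are open in $X_d$, and $X_d$ has finitely many components. If
$\dim X_d>d$, countably many $d$-dimensional orbits cannot cover $X_d$.
\end{proof}

\begin{theorem}\label{thm:orbits}
$H$ has finitely many orbits on $G/P$ if and only if $\Ad(G)\lie{n}_P$ satisfies
\eqref{eq:U}.
\end{theorem}

\begin{proof}
Assume that there are finitely many orbits. Let $f$ be a real $H$-invariant
polynomial, homogeneous of degree $k>0$, and put $F=f\circ\Phi$. Since $F$ is
$H$-invariant, its Hamiltonian flow preserves $Z$. Let $c(t)$ be a trajectory in $Z$.
As $Z$ is a finite union of the locally closed sets $T_O^*X$, the curve stays in one
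of them during some time interval. There $\alpha(\dot c)=0$, whereas
$\alpha(\dot c)=kF(c)$ by Euler's identity. Since $F$ is constant along $c$, we get
$F=0$ on $Z$. Lemma~\ref{lem:minimal} now gives \eqref{eq:U}.

For the converse we adapt Ginzburg's argument for the global nilpotent cone
\cite{Gi}. Under \eqref{eq:U},
\[
Z=\bigcup_{Y\in\lie{a}_H}K_H\cdot\bigl(Z\cap\Phi^{-1}(\lie{n}_Y)\bigr),
\]
and only finitely many spaces $\lie{n}_Y$ occur. Each $\lie{n}_Y^\perp$ is a parabolic
subalgebra of $\lie{g}$. Hence $\Phi^{-1}(\lie{n}_Y)$ is a finite union of conormal
bundles, by the Bruhat decomposition. Divide $Z\cap\Phi^{-1}(\lie{n}_Y)$ into finitely
many semialgebraic manifolds $Z'$, each contained in one of these bundles.

The pull-back of $\alpha$ under the action map $K_H\times Z'\to T^*X$ vanishes along
$Z'$. It also vanishes along $K_H$, because $Z'\subset Z$. So the pull-back of the
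symplectic form is zero, and the map has rank at most $\dim X$. It follows that
$\dim Z\le\dim X$. The fibers of $Z$ over $X_d$ have dimension $\dim X-d$. Therefore
$\dim X_d\le d$, and Lemma~\ref{lem:count} applies.
\end{proof}

\section{Levi faces and invariant measures}

By a \emph{split torus} we mean the identity component of the real points of an
$\R$-split algebraic torus. Let $S$ be a split torus in $A_H=\exp\lie{a}_H$. The
centralizers $H^S\subset G^S$ again form a reductive pair. The fixed point set $X^S$
is a compact manifold with tangent spaces $\lie{g}^S\cdot x$. Hence it is a finite
union of $G^S$-orbits $G^S/(G^S\cap G_x)$, and these are flag varieties of $G^S$. We
call them, with the action of $H^S$, the \emph{Levi faces} of $X$. The trivial torus
gives $X$ itself.

\begin{lemma}\label{lem:faces}
If $H$ has finitely many orbits on $X$, then $H^S$ has finitely many orbits on $X^S$
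for every $S$. Otherwise some Levi face contains uncountably many $H^S$-orbits which
carry an invariant measure.
\end{lemma}

\begin{proof}
For an $H$-orbit $O$, the semialgebraic manifold $O^S$ has tangent spaces
$\lie{h}^S\cdot x$. So the $H^S$-orbits in it are open and finite in number. This
proves the first assertion.

For the second, choose $S$ of maximal dimension such that $H^S$ has infinitely many
orbits on $X^S$. By Lemma~\ref{lem:count} there are uncountably many. The variety $X$
embeds in a projective space on which $A_H$ acts diagonally. Hence only finitely many
tori $S'$ arise as identity components of stabilizers in $A_H$.

Suppose that the stabilizer $R$ in $H^S$ of a point $x\in X^S$ contains a split torus
larger than $S$. Then an $H^S$-translate of $x$ lies in $X^{S'}$ for one of these
tori $S'\supsetneq S$. By the maximality of $S$, this happens for only finitely many
orbits. For the remaining orbits, every split torus of $R$ lies in the central
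subgroup $S$. The character $|\det\Ad_R|$ is then trivial on split tori, on compact
subgroups and on unipotent subgroups, so it is trivial. Thus $R$ and $H^S$ are both
unimodular, and $H^S/R$ has an invariant measure.
\end{proof}

The next construction is a variant of Tauchi's use of integration over orientable
orbits \cite{T3}.

\begin{lemma}\label{lem:measures}
Suppose that uncountably many $H$-orbits in $X$ carry an invariant measure. Put
$\cW_d=\ext^d\lie{h}^*\otimes\ext^dTX$. Then, for some $d$ and $N$, the $H$-invariant
measures on $X$ with values in $\cW_d^{\otimes N}$ form an infinite dimensional space.
\end{lemma}

\begin{proof}
The $d$-th exterior power of the map $\lie{h}\to T_xX$ is an invariant section $\omega$
of $\cW_d$. Let $O$ be a $d$-dimensional orbit with an invariant measure $m_O$. The
boundary of $O$ consists of orbits of smaller dimension, so
$O=\{x\in\overline O\mid\omega(x)\ne0\}$.

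With respect to a $K$-invariant Riemannian metric, the bounded semialgebraic set $O$
has finite volume, and $m_O$ has a continuous semialgebraic density $\phi$. By the
{\L}ojasiewicz inequality \cite[Prop.~2.6.4]{BCR}, the function $|\omega|^N\phi$ is
bounded on $O$ for some $N$. Then $\omega^{\otimes N}m_O$ is a nonzero finite invariant
measure on $X$. Infinitely many orbits share the same pair $(d,N)$, and their measures
are concentrated on disjoint sets.
\end{proof}

\section{Degenerate principal series representations}

\subsection{The compact picture}

Write $\varpi$ for the action of $G$ on $\Ind_P^G\tau$. A $K$-invariant Hermitian
metric on the bundle and a $K$-invariant measure on $X=G/P$ define an $L^2$-norm
$\norm{\cdot}$. For an orthonormal basis $(K_i)$ of $\lie{k}$, put
\[
\Lambda=\Bigl(1-\sum_i\varpi(K_i)^2\Bigr)^{1/2},\qquad \norm{u}_s=\norm{\Lambda^su}.
\]
We use the standard calculus of pseudodifferential operators
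\cite[Ch.~XVIII]{H2}, and we write symbols as functions of
$\xi=\Phi(x,\eta)$. Since $B(\xi,\xi)=0$, the $\lie{k}$-component of $\xi$ has length
$|\xi|/\sqrt2$. Thus $\Lambda$ is elliptic of order one, with scalar principal symbol
$|\xi|/\sqrt2$.

For $Y\in\lie{g}$, the differential operator $\varpi(Y)$ has scalar principal symbol
$\pm iB(Y,\xi)$, and $\varpi(Y)+\varpi(Y)^*$ has order zero. By \eqref{eq:gradient},
the operator $[\Lambda,\varpi(Y)]\Lambda^{-1}$ has order zero and the real scalar
principal symbol
\begin{equation}\label{eq:symbol}
m_Y=\pm B(Y,[\xi,\theta\xi])/|\xi|^2 .
\end{equation}
The signs depend on conventions and will play no role. The operator
$\Lambda^s\varpi(Y)\Lambda^{-s}-\varpi(Y)$ has order zero and principal symbol $s\,m_Y$.

\subsection{Wave front sets}

Let $\Pi=\Pi_2/\Pi_1$, where $\Pi_1\subset\Pi_2$ are closed subrepresentations of
$\Ind_P^G\tau$. Let $E$ be the orthogonal projection onto
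$\overline{\Pi_2}\ominus\overline{\Pi_1}$, the closures being taken in $L^2$. It
commutes with $K$, and hence with $\Lambda$. The character of $\Pi$ is
$\Theta(\varphi)=\tr(\varpi(\varphi)E)$.

\begin{lemma}\label{lem:WFbound}
$\WF(\Pi)\subset\Ad(G)\lie{n}_P$.
\end{lemma}

\begin{proof}
To obtain $\Theta$, we pull back the Schwartz kernel of $E$ by the submersion
$G\times X\to X\times X$, $(g,x)\mapsto(g^{-1}x,x)$, apply the smooth bundle map given
by $g$, take the trace, and integrate over the compact manifold $X$. The wave front
set of the pull-back consists of pulled back covectors. At $(e,x)$ the $G$-component
of such a covector annihilates $\lie{g}_x$. The rule for wave front sets under
integration \cite[\S8.2]{H2} gives $\WF(\Pi)\subset\bigcup_x\lie{g}_x^\perp$.
\end{proof}

For unitary representations, a statement of the following kind is due to Howe
\cite{Ho}. His positivity argument survives without unitarity, up to terms of lower
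order.

\begin{lemma}\label{lem:smoothing}
Let $\Pi\subset\Ind_P^G\tau$ be a closed subrepresentation. Put
$\Xi=\WF(\Pi)\cup-\WF(\Pi)$ and $\Omega=T^*X\setminus\Phi^{-1}(\Xi)$. If $\Psi$ is a
pseudodifferential operator with microsupport in $\Omega$, then
$\norm{\Psi u}\le C\norm{u}_{-1}$ for all $u\in\Pi$.
\end{lemma}

\begin{proof}
Let $\chi\in C_c^\infty(\lie{g})$ have small support and equal $1$ near $0$. For an even
symbol $a\in S^m(\lie{g})$ with inverse Fourier transform $\check a$, put
\[
\Op(a)=\int_{\lie{g}}\chi(Y)\check a(Y)\,\varpi(\exp Y)\,dY .
\]
Locally in $x$, choose coordinates $(y',y'')$ near $0\in\lie{g}$ such that $y'$ is the
displacement $\exp(-Y)x-x$ in a chart of $X$. The distribution $\chi\check a$ is conormal
to $0$, and this class is invariant under changes of coordinates \cite[\S18.2]{H2}.
Integration in $y''$ restricts its symbol to the covectors with vanishing
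$y''$-component. Hence $\Op(a)$ is a pseudodifferential operator of order $m$, with
principal symbol $a\circ\Phi$, and it depends continuously on $a$. If $a$ is supported in
a closed cone $\Gamma=-\Gamma$, then $\Op(a)$ is microsupported in $\Phi^{-1}(\Gamma)$,
uniformly for $a$ in a bounded set.

We claim that $\Psi E$ is Hilbert--Schmidt for every $\Psi$ microsupported in $\Omega$.
This is clear in orders $t<-\frac12\dim X$. Assume it in order $t$, and let $\Psi$ have
order $t+\frac12$. Choose a closed cone $\Gamma=-\Gamma$ with $\Gamma\cap\Xi=\{0\}$, and a
real even symbol $b$ of order $t+\frac12$ supported in $\Gamma$, such that $b\circ\Phi$ is
elliptic on the microsupport of $\Psi$. Shrink the support of $\chi$ so that the Fourier
transform of $\chi\cdot\exp^*\Theta$ decreases rapidly on $\Gamma$.

Put $b_\epsilon(\xi)=b(\xi)\beta(\epsilon\xi)$, where $\beta$ is a real even cut-off function
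equal to $1$ near $0$. Then
\[
\tr\bigl(\Op(b_\epsilon^2)E\bigr)=\bigl\langle\chi\cdot\exp^*\Theta,\,(b_\epsilon^2)^\vee\bigr\rangle
\]
stays bounded as $\epsilon\to0$. The operators
$R_\epsilon=\Op(b_\epsilon)^*\Op(b_\epsilon)-\Op(b_\epsilon^2)$ form a bounded family of order
$2t$, uniformly microsupported in $\Phi^{-1}(\Gamma)$. Take $\Psi_0$ of order zero,
microsupported in $\Omega$ and microlocally equal to $1$ near $\Phi^{-1}(\Gamma)\setminus 0$.
Then $R_\epsilon-\Psi_0^*R_\epsilon\Psi_0$ is uniformly smoothing, so
\[
|\tr(R_\epsilon E)|\le
\norm{\Lambda^{-t}R_\epsilon\Lambda^{-t}}\,\norm{\Lambda^t\Psi_0E}_{\mathrm{HS}}^2+C .
\]
This is bounded by the induction hypothesis. Hence $\norm{\Op(b_\epsilon)E}_{\mathrm{HS}}$
is bounded, and $\Op(b)E$ is Hilbert--Schmidt. By ellipticity, so is $\Psi E$.

The lemma follows from the claim for $\Psi\Lambda$, because
$\Psi u=(\Psi\Lambda E)\Lambda^{-1}u$.
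\end{proof}

\section{Finiteness of homology}

Let $(Y_j)$ be an orthonormal basis of $\lie{s}_H$. On $\ext\lie{s}_H$, let $e_j$ be
exterior multiplication by $Y_j$ and let $\iota_j$ be its adjoint. The homology
$H_\bullet(\lie{h},K_H;\Pi)$ is computed by the complex
\[
C^\infty_\bullet=\bigl(\ext^\bullet\lie{s}_H\otimes\Pi\bigr)^{K_H},
\qquad \partial=\sum_j\iota_j\otimes\Pi(Y_j).
\]
The continuous dual of $H_0$ is $\Hom_H(\Pi,\C)$.

\begin{theorem}\label{thm:homology}
Let $\Pi$ be a Casselman--Wallach representation of $G$ such that $\WF(\Pi)$ satisfies
\eqref{eq:U}. Then $H_q(\lie{h},K_H;\Pi)$ is finite dimensional and Hausdorff for every $q$.
\end{theorem}

The proof occupies this section. By Casselman's embedding theorem and the
Casselman--Wallach theorem \cite[Chs.~4 and 11]{Wa}, $\Pi$ is a closed subrepresentation
of $\Ind_P^G\tau$ for a minimal parabolic subgroup $P$ and some finite dimensional
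$\tau$. We fix such an embedding; minimality of $P$ will not be used.

Let $C^s$ be the completion of $C^\infty$ in the norm $\norm{\cdot}_s$, and put
\[
\cC^s=\{v\in C^s\mid\partial v\in C^s\}.
\]
With the graph norm, $\cC^s$ is a complex of Hilbert spaces. The inclusion
$C^s\to C^{s-1}$ is compact.

\subsection{The basic estimate}

For $s\ge1$ and $0\le\epsilon\le1$, put
\[
J=(1+\epsilon\Lambda)^{-1},\qquad W=\Lambda^sJ,\qquad D=W\partial W^{-1}.
\]
We regard $D$ as a closed operator in $C^0$ with its maximal domain, and denote its
adjoint in $C^0$ by $D^*$. Below, constants $C$ are independent of $s$ and $\epsilon$,
while constants $C_s$ may depend on $s$ but not on $\epsilon$.

\begin{lemma}\label{lem:estimate}
There is an integer $s_0$ such that, for $s\ge s_0$ and all $u$ in the domains of both
$D$ and $D^*$,
\[
\norm{u}\le C_s\bigl(\norm{Du}+\norm{D^*u}+\norm{u}_{-2}\bigr).
\]
\end{lemma}

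\begin{proof}
Suppose first that $u\in C^\infty$. Write $T\equiv T'$ if
$\norm{(T-T')u}\le C\norm{u}+C_s\norm{u}_{-1}$. Let $\varpi(Y_j)=A_j+B_j$, with $A_j$
formally skew-adjoint and $B_j$ self-adjoint of order zero. Let $M_j$ be a self-adjoint
operator of order zero with principal symbol $m_{Y_j}$.

\emph{Step 1: the operator $D+D^*$.}
We have $\norm{\epsilon\Lambda J}\le1$ and
\[
JTJ^{-1}=T+(\epsilon\Lambda J)\Lambda^{-1}[T,\Lambda],\qquad
J^{-1}TJ=T+[\Lambda,T]\Lambda^{-1}(\epsilon\Lambda J).
\]
Apply this to $T=\Lambda^{\pm s}\varpi(Y_j)\Lambda^{\mp s}$ and to
$T=\Lambda^{\pm s}B_j\Lambda^{\mp s}$. In both cases $[T,\Lambda]$ has order at most one, and
its symbol of order one does not depend on $s$. Therefore
\[
W^{\pm1}\varpi(Y_j)W^{\mp1}\equiv A_j\pm sM_j,\qquad W^{\pm1}B_jW^{\mp1}\equiv0 .
\]
Since $\varpi(Y_j)^*=-\varpi(Y_j)+2B_j$, and since $\varpi(Y_j)$ and $W$ preserve $\Pi$,
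\begin{equation}\label{eq:adjoint}
D^*u=-\sum_je_jW^{-1}\varpi(Y_j)Wu+2E\sum_je_jW^{-1}B_jWu .
\end{equation}
Put $c_j=\iota_j-e_j$ and $\hat c_j=\iota_j+e_j$. We obtain
\begin{equation}\label{eq:dirac}
D+D^*\equiv\cA+s\cM,\qquad \cA=\sum_jc_jA_j,\quad\cM=\sum_j\hat c_jM_j .
\end{equation}

\emph{Step 2: its square.}
Distinct operators among the $c_j$ and $\hat c_j$ anticommute, and $c_j^2=-1$,
$\hat c_j^2=1$. The operators $\cA$ and $\cM$ are symmetric, and
\begin{align*}
(\cA+s\cM)^2={}&-\sum_jA_j^2+s^2\sum_jM_j^2+\sum_{i<j}c_ic_j[A_i,A_j]\\
&+s\sum_{i,j}c_i\hat c_j[A_i,M_j]+s^2\sum_{i<j}\hat c_i\hat c_j[M_i,M_j].
\end{align*}
The principal symbols are scalar, so $[A_i,M_j]$ has order $0$ and $[M_i,M_j]$ has order
$-1$. Up to order zero, $[A_i,A_j]$ equals $\varpi([Y_i,Y_j])$, and
$[Y_i,Y_j]\in\lie{k}_H$. The $K_H$-invariance of $u$ gives
\begin{equation}\label{eq:compact}
\norm{\varpi(Y)u}\le C|Y|\,\norm{u}\qquad(Y\in\lie{k}_H).
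\end{equation}
Consequently, with $\cE(u)=\sum_j\norm{A_ju}^2+s^2\sum_j\norm{M_ju}^2$,
\begin{equation}\label{eq:square}
\norm{(\cA+s\cM)u}^2\ge\cE(u)-Cs\norm{u}^2-C_s\norm{u}_{-1}^2 .
\end{equation}

\emph{Step 3: ellipticity.}
Consider the operators $\Lambda^{-1}A_j$, $M_j$ and $\Lambda^{-1}\varpi(Y)$, with $Y$ in a basis
of $\lie{k}_H$. By \eqref{eq:symbol}, their principal symbols vanish simultaneously exactly
where $\xi\in\lie{h}^\perp$ and $[\xi,\theta\xi]\in\lie{h}^\perp$. By \eqref{eq:U} and
Lemma~\ref{lem:minimal}, this closed conic subset of $T^*X\setminus0$ lies in the set
$\Omega$ of Lemma~\ref{lem:smoothing}. Adding one operator $\Psi$ of order zero,
microsupported in $\Omega$, we get an elliptic system. Its elliptic estimate, together with
Lemma~\ref{lem:smoothing} and \eqref{eq:compact}, yields
\[
\norm{u}^2\le C\Bigl(\sum_j\norm{\Lambda^{-1}A_ju}^2+\sum_j\norm{M_ju}^2+\norm{u}_{-1}^2\Bigr).
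\]
Moreover
\[
\norm{\Lambda^{-1}A_ju}\le s^{-1}\norm{A_ju}+s\norm{\Lambda^{-2}A_ju}
\le s^{-1}\norm{A_ju}+C_s\norm{u}_{-1}.
\]
Hence
\begin{equation}\label{eq:elliptic}
s^2\norm{u}^2\le C\,\cE(u)+C_s\norm{u}_{-1}^2 .
\end{equation}

\emph{Step 4: conclusion.}
Combining \eqref{eq:dirac}, \eqref{eq:square} and \eqref{eq:elliptic}, we find
\[
(s^2-Cs)\norm{u}^2\le C\norm{(D+D^*)u}^2+C_s\norm{u}_{-1}^2 .
\]
Take $s_0>C$, and use $\norm{u}_{-1}\le\delta\norm{u}+\delta^{-1}\norm{u}_{-2}$ with $\delta$
small. This proves the lemma for smooth $u$.

Both $D$ and the operator \eqref{eq:adjoint} are sums of a pseudodifferential operator of
order one and a bounded operator. The mollifiers $e^{-t\Lambda^2}$ map $C^0$ into $C^\infty$.
By Friedrichs' lemma, their commutators with these two operators are uniformly bounded and
tend strongly to $0$ as $t\to0$. The general case follows.
\end{proof}

The same mollifiers show that $C^\infty$ is dense in every $\cC^s$.

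Now take $\epsilon=0$ and $s\ge s_0$. By the lemma and the compactness of $C^0\to C^{-2}$,
every bounded sequence $u_n$ with $Du_n\to0$ and $D^*u_n\to0$ has a convergent subsequence.
A complex of closed, densely defined operators with this property has closed ranges and
finite dimensional homology \cite[\S1.1]{H1}. Thus $\partial\cC^s$ is closed in $C^s$, and
$H_\bullet(\cC^s)$ is finite dimensional.

\subsection{Passage to smooth vectors}

We vary the weight, in the manner of \cite[\S3.4]{H1}.

\begin{lemma}\label{lem:regularity}
For $s\ge s_0$, the inclusion $\cC^{s+1}\to\cC^s$ induces an isomorphism in homology.
\end{lemma}

\begin{proof}
Injectivity and surjectivity both follow from this claim: if $v\in C^s$ and
$\partial v\in C^{s+1}$, then $v+\partial\cC^s$ meets $C^{s+1}$.

For $0<\epsilon\le1$ put $W_\epsilon=\Lambda^{s+1}(1+\epsilon\Lambda)^{-1}$. The norm
$\norm{W_\epsilon\,\cdot\,}$ is equivalent to $\norm{\cdot}_s$, is at least
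$\frac12\norm{\cdot}_s$, and increases to $\norm{\cdot}_{s+1}$ as $\epsilon\to0$. Let
$v_\epsilon$ minimize it on the closed affine space $v+\partial\cC^s$. Then
$W_\epsilon v_\epsilon$ is orthogonal to $W_\epsilon\partial\cC^s$, so it is annihilated by the
adjoint of $W_\epsilon\partial W_\epsilon^{-1}$. Lemma~\ref{lem:estimate} for $s+1$ gives
\begin{equation}\label{eq:uniform}
\norm{W_\epsilon v_\epsilon}\le C_s\bigl(\norm{\partial v}_{s+1}+\norm{v_\epsilon}_{s-1}\bigr).
\end{equation}
If the left side stays bounded along a sequence $\epsilon\to0$, then a weak limit of the
$v_\epsilon$ in $C^s$ lies in $C^{s+1}\cap(v+\partial\cC^s)$, as required.

Otherwise put $w_\epsilon=v_\epsilon/\norm{W_\epsilon v_\epsilon}$. Along a subsequence,
$w_\epsilon$ converges to some $w\in C^{s+1}$, weakly in $C^s$ and strongly in $C^{s-1}$, and
$W_\epsilon w_\epsilon\to\Lambda^{s+1}w$ weakly. By \eqref{eq:uniform} we have $w\neq0$. Since
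$v/\norm{W_\epsilon v_\epsilon}\to0$, we also have $w\in\partial\cC^s$. As
$W_\epsilon w\to\Lambda^{s+1}w$ strongly,
\[
0=\langle W_\epsilon w_\epsilon,W_\epsilon w\rangle\longrightarrow\norm{w}_{s+1}^2 ,
\]
which is a contradiction.
\end{proof}

The maps $\cC^{s+1}\to\cC^s$ have dense range. By the Mittag-Leffler theorem, the sequence of
complexes
\[
0\longrightarrow C^\infty\longrightarrow\prod_{s}\cC^s
\xrightarrow{\ 1-\mathrm{shift}\ }\prod_{s}\cC^s\longrightarrow0
\]
is exact, where $s$ runs over the integers $\ge s_0$. Its long exact sequence and
Lemma~\ref{lem:regularity} give
\begin{equation}\label{eq:compare}
H_q(\lie{h},K_H;\Pi)\simeq H_q(\cC^s)\qquad\text{for integers }s\ge s_0 .
\end{equation}
Finite dimensional homology of a Fr\'echet complex is Hausdorff, by the open mapping
theorem. This proves Theorem~\ref{thm:homology}.

\section{Intertwiners between degenerate principal series}\label{sec:intertwiners}

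We return to a reductive pair $L\subset G$, and apply the preceding sections to the diagonal
subgroup $H\simeq L$ of $G\times L$. Here
\[
\lie{h}^\perp=\{(\xi,-\pr\xi)\mid\xi\in\lie{g}\},
\]
and $(\xi,-\pr\xi)$ is unstable exactly when $0\in\overline{\Ad(L)\xi}$.

Recall that $\Hom_L(\Pi,\pi)\simeq\Hom_H(\Pi\,\widehat\otimes\,\pi^\vee,\C)$. Indeed, an
invariant bilinear form defines a map from $\Pi$ to the distribution vectors of $\pi$. This
map takes values in $\pi$ by the Dixmier--Malliavin theorem, and it is continuous by the
closed graph theorem.

\subsection{Finite multiplicities}

\begin{theorem}\label{thm:pair}
Let $\Pi$ and $\pi$ be Casselman--Wallach representations of $G$ and $L$. Assume that
$0\in\overline{\Ad(L)\xi}$ for every $\xi\in\WF(\Pi)$ with $\pr\xi\in\WF(\pi)$. Then
$\Hom_L(\Pi,\pi)$ and all $\Ext_L^q(\Pi,\pi)$ are finite dimensional.
\end{theorem}\begin{proof}
The character of $\Pi\,\widehat\otimes\,\pi^\vee$ is $\Theta_\Pi(g)\Theta_\pi(l^{-1})$. Its
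wave front set lies in $\WF(\Pi)\times(-\WF(\pi))$, so it satisfies \eqref{eq:U}. Apply
Theorem~\ref{thm:homology}.
\end{proof}

The Levi faces of $X=G/P\times L/Q$ are again double flag varieties, of the form
$G^S/P'\times L^S/Q'$. If $(G,L)$ is a symmetric pair, so is $(G^S,L^S)$.

\begin{theorem}\label{thm:main}
For a real double flag variety $X=G/P\times L/Q$, the following are equivalent.
\begin{enumerate}
\item $L$ has finitely many orbits on $X$.
\item $0\in\overline{\Ad(L)\xi}$ for every $\xi\in\Ad(G)\lie{n}_P$ with
$\pr\xi\in\Ad(L)\lie{n}_Q$.
\item For all finite dimensional representations $\tau$ of $P$ and $\sigma$ of $Q$, and all
subquotients $\Pi$ of $\Ind_P^G\tau$ and $\pi$ of $\Ind_Q^L\sigma$,
\[
\dim\Ext_L^q(\Pi,\pi)<\infty\qquad(q\ge0),
\]
and the same holds for every Levi face of $X$.
\item For all irreducible finite dimensional $\tau$ and $\sigma$,
\[
\dim\Hom_L(\Ind_P^G\tau,\Ind_Q^L\sigma)<\infty,
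\]
and the same holds for every Levi face of $X$.
\end{enumerate}
\end{theorem}

\begin{proof}
The equivalence of (1) and (2) is Theorem~\ref{thm:orbits}. Under these conditions,
Lemma~\ref{lem:WFbound} and Theorem~\ref{thm:pair} give the finiteness in (3) for $X$. By
Lemma~\ref{lem:faces} the Levi faces also satisfy (1), so (3) holds. Clearly (3) implies (4).

Suppose that (1) fails. Lemmas~\ref{lem:faces} and \ref{lem:measures} provide a Levi face
$X'=G^S/P'\times L^S/Q'$ and integers $d$, $N$ with the following property: the space of
smooth sections of
\[
\bigl(\ext^d\lie{l}^S\otimes\ext^dT^*X'\bigr)^{\otimes N}
\]
has infinitely many linearly independent continuous $L^S$-invariant functionals. This bundle
is homogeneous under $G^S\times L^S$, if the second factor acts on $\lie{l}^S$. Take a
composition series of its fiber under $P'\times Q'$. Induction is exact, so the same property
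holds for the bundle induced from one of the irreducible factors $\tau\boxtimes\sigma'$.

Finally, $\Ind_{Q'}^{L^S}\sigma'$ is the contragredient of $\Ind_{Q'}^{L^S}\sigma$ for an
irreducible $\sigma$. Thus $\Hom_{L^S}(\Ind_{P'}^{G^S}\tau,\Ind_{Q'}^{L^S}\sigma)$ is infinite
dimensional, and (4) fails.
\end{proof}

Taking $Q=L$, we see in particular that $\#(L\backslash G/P)<\infty$ implies
$\dim\Hom_L(\Ind_P^G\tau,\sigma)<\infty$ for all finite dimensional $\tau$ and $\sigma$. This
is the implication which fails for the non-reductive subgroup of \cite{T1}.

\begin{remark}\label{rem:converse}
Infinite multiplicities are known to occur on $X$ itself if $X$ has no open orbit \cite{KO},
or if it has infinitely many orientable orbits \cite{T3}. We pass to a Levi face because the
orbits in an infinite family may be non-orientable and have no invariant measure.
\end{remark}

\subsection{Holomorphic families}

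Fix $\tau$ and $\sigma$, and twist them by the characters $e^\nu$ and $e^\mu$ of the split
components of $P$ and $Q$. For
$\lambda=(\nu,\mu)\in\lie{a}_{P,\C}^*\times\lie{a}_{Q,\C}^*$ put
\[
m_q(\lambda)=\dim\Ext_L^q\bigl(\Ind_P^G(\tau\otimes e^\nu),\Ind_Q^L(\sigma\otimes e^\mu)\bigr).
\]
In the compact picture, intertwiners are given by distribution sections of a bundle on $X$
which does not depend on $\lambda$. For spherical principal series of strongly spherical
pairs, part (3) below is due to Frahm \cite{Fr}, with explicit kernels.

\begin{theorem}\label{thm:family}
Let $X$ be of finite type.
\begin{enumerate}
\item The sets $\{\lambda\mid m_q(\lambda)\ge k\}$ are closed analytic subsets.
\item $\sum_q(-1)^qm_q(\lambda)$ is independent of $\lambda$.
\item Put $m=\min_\lambda m_0(\lambda)$. There are $m$ families of intertwiners, with kernels
entire in $\lambda$, which form a basis of the space of all intertwiners for every $\lambda$
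outside a proper analytic subset.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply the proof of Theorem~\ref{thm:homology} to the full degenerate principal series of
$G\times L$ on $X$, so that $E=1$. The operator $\Lambda$ is independent of $\lambda$. We have
$\partial_\lambda=\partial_0+b(\lambda)$, where $b(\lambda)$ is a bundle map linear in $\lambda$.
Hence the spaces $\cC^s$ do not depend on $\lambda$. The operator $\partial_\lambda$ maps $\cC^s$
to itself, is bounded by the closed graph theorem, and is affine in $\lambda$. In the notation
of Lemma~\ref{lem:estimate}, $Wb(\lambda)W^{-1}$ and its adjoint are $\equiv0$, uniformly for
bounded $\lambda$. So one $s_0$ serves in \eqref{eq:compare} for all $\lambda$ in a bounded set.

Fix $\lambda_0$ and a large $s$. Decompose $\cC^s_q=I_q\oplus F_q\oplus N_q$ into closed
subspaces, where $I_q$ is the image and $I_q\oplus F_q$ the kernel of $\partial_{\lambda_0}$. By
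\eqref{eq:compare} we may take $F_q\subset C^\infty_q$, finite dimensional and independent of
$s$. The component $N_q\to I_{q-1}$ of $\partial_\lambda$ remains invertible near $\lambda_0$.
Eliminating it gives a homotopy equivalence, holomorphic in $\lambda$, with a complex of finite
matrices $d_q(\lambda):F_q\to F_{q-1}$. Therefore
\[
m_q=\dim F_q-\operatorname{rank}d_q-\operatorname{rank}d_{q+1},
\]
which proves (1) and (2).

Restriction to $F_0$ identifies the sheaf of holomorphic families of invariant functionals,
near $\lambda_0$, with the kernel of the transpose of $d_1$. This identification does not depend
on $s$. So the sheaf is coherent, and by Cartan's Theorem~A its stalks are generated by global
sections. Near a point where $m_0=m$, the matrix $d_1$ has constant rank. Hence we can choose
$m$ global sections whose values at that point are linearly independent. They remain so outside
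a proper analytic subset, and (3) follows from (1).
\end{proof}

\subsection{Examples}

We close with two varieties of finite type whose complexifications have infinitely many orbits.
Neither \cite{T2} nor the orbit criterion of \cite{AG} applies to them. For large $n$ they also
lie outside the real spherical setting of \cite{KO}.

First let $L=\GL_n(\HH)$, embedded diagonally in $G=L\times L$, and let
\[
X=\bigl(\PP(\HH^n)\times L/Q_1\bigr)\times L/Q_2
\]
for any parabolic subgroups $Q_1$ and $Q_2$. Two flags have finitely many relative positions and
are adapted to a common basis. Their joint stabilizer contains $(\HH^\times)^n$, which has
finitely many orbits on $\PP(\HH^n)$. Thus $X$ is of finite type, and Theorem~\ref{thm:main}
gives finite multiplicities in the corresponding tensor products. In the complexification,
$\PP(\HH^n)$ becomes the Grassmannian of planes in $\C^{2n}$. By \cite[Theorem~2.2]{MWZ}, there
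are infinitely many complex orbits as soon as $Q_1$ and $Q_2$ both have at least four blocks.

Next let $V$ be the real vector space of chains of $\HH$-linear maps
\[
\HH\longrightarrow\HH^n\longrightarrow\HH^n\longrightarrow\HH^n .
\]
Put $G=\GL_\R(V)$, $Q=L=\GL_n(\HH)^3$ and $X=\PP(V)$. Under $\HH^\times\times L$, every chain is
equivalent to one whose matrices have entries $0$ and $1$. Such a chain is fixed by the diagonal
copy of $\HH^\times$, so $L$ alone has finitely many orbits. After complexification the first map
has source $\C^2$, on which $L_\C$ does not act, and its kernel is a continuous invariant. For
$n\ge2$, the dimension $8n^2+4n-1$ of $X$ exceeds the dimension $6n^2+6n$ of a minimal parabolic
subgroup of $L$. So $X$ is not even a real spherical $L$-variety. Nevertheless, every finite
dimensional representation of $L$ occurs with finite multiplicity as a quotient of each
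degenerate principal series of $G$ on $X$.

\begin{thebibliography}{99}

\bibitem{AG} A.~Aizenbud and D.~Gourevitch, \emph{Finite multiplicities beyond spherical spaces},
arXiv:2109.00204.

\bibitem{AGKL} A.~Aizenbud, D.~Gourevitch, B.~Kr\"otz and G.~Liu, \emph{Hausdorffness for Lie
algebra homology of Schwartz spaces and applications to the comparison conjecture}, with erratum,
arXiv:1403.5917.

\bibitem{BV} D.~Barbasch and D.~Vogan, \emph{The local structure of characters}, J. Funct. Anal.
\textbf{37} (1980).

\bibitem{Bi} D.~Birkes, \emph{Orbits of linear algebraic groups}, Ann. of Math. \textbf{93} (1971).

\bibitem{BCR} J.~Bochnak, M.~Coste and M.-F.~Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem{Fr} J.~Frahm, \emph{Symmetry breaking operators for strongly spherical reductive pairs},
Publ. RIMS \textbf{59} (2023).

\bibitem{FN1} L.~Fresse and K.~Nishiyama, \emph{Overview on the theory of double flag varieties for
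symmetric pairs}, arXiv:2309.17085.

\bibitem{FN2} L.~Fresse and K.~Nishiyama, \emph{Double flag varieties of Levi type with a finite
number of orbits}, arXiv:2609.21092.

\bibitem{Gi} V.~Ginzburg, \emph{The global nilpotent variety is Lagrangian}, Duke Math. J.
\textbf{109} (2001).

\bibitem{GGHW} Y.~Guedes Bonthonneau, C.~Guillarmou, J.~Hilgert and T.~Weich,
\emph{Ruelle--Taylor resonances of Anosov actions}, arXiv:2007.14275.

\bibitem{HNOO} X.~He, K.~Nishiyama, H.~Ochiai and Y.~Oshima, \emph{On orbits in double flag
varieties for symmetric pairs}, arXiv:1208.2084.

\bibitem{H1} L.~H\"ormander, \emph{$L^2$ estimates and existence theorems for the $\bar\partial$
operator}, Acta Math. \textbf{113} (1965).

\bibitem{H2} L.~H\"ormander, \emph{The analysis of linear partial differential operators I, III},
Springer, 1983, 1985.

\bibitem{Ho} R.~Howe, \emph{Wave front sets of representations of Lie groups}, in: Automorphic
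forms, representation theory and arithmetic (Bombay, 1979), Tata Institute, 1981.

\bibitem{KN} G.~Kempf and L.~Ness, \emph{The length of vectors in representation spaces}, in:
Lecture Notes in Math. \textbf{732}, Springer, 1979.

\bibitem{Ki} M.~Kitagawa, \emph{Uniformly bounded multiplicities, polynomial identities and
coisotropic actions}, arXiv:2109.05555.

\bibitem{Ko} T.~Kobayashi, \emph{Discrete decomposability of the restriction of
$A_{\lie{q}}(\lambda)$ with respect to reductive subgroups II}, Ann. of Math. \textbf{147} (1998).

\bibitem{KO} T.~Kobayashi and T.~Oshima, \emph{Finite multiplicity theorems for induction and
restriction}, Adv. Math. \textbf{248} (2013).

\bibitem{KS} T.~Kobayashi and B.~Speh, \emph{Symmetry breaking for representations of rank one
orthogonal groups}, Mem. Amer. Math. Soc. \textbf{238} (2015).

\bibitem{MWZ} P.~Magyar, J.~Weyman and A.~Zelevinsky, \emph{Multiple flag varieties of finite
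type}, Adv. Math. \textbf{141} (1999).

\bibitem{NOc} K.~Nishiyama and H.~Ochiai, \emph{Double flag varieties for a symmetric pair and
finiteness of orbits}, J. Lie Theory \textbf{21} (2011).

\bibitem{NO} K.~Nishiyama and B.~{\O}rsted, \emph{Real double flag varieties for the symplectic
group}, arXiv:1703.06852.

\bibitem{RS} R.~Richardson and P.~Slodowy, \emph{Minimum vectors for real reductive algebraic
groups}, J. London Math. Soc. \textbf{42} (1990).

\bibitem{Ro} W.~Rossmann, \emph{Picard--Lefschetz theory and characters of a semisimple Lie group},
Invent. Math. \textbf{121} (1995).

\bibitem{T1} T.~Tauchi, \emph{Dimension of the space of intertwining operators from degenerate
principal series representations}, arXiv:1708.00610.

\bibitem{T3} T.~Tauchi, \emph{Relationship between orbit decomposition on the flag varieties and
multiplicities of induced representations}, Proc. Japan Acad. Ser. A \textbf{95} (2019).

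\bibitem{T2} T.~Tauchi, \emph{A generalization of the Kobayashi--Oshima uniformly bounded
multiplicity theorem}, Internat. J. Math. \textbf{32} (2021).

\bibitem{Wa} N.~Wallach, \emph{Real reductive groups I, II}, Academic Press, 1988, 1992.

\bibitem{Wi} E.~Witten, \emph{Supersymmetry and Morse theory}, J. Differential Geom. \textbf{17}
(1982).

\end{thebibliography}

\end{document}
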